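\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\begin{center}
{\LARGE\bf Hypertranscendence and values\\[1ex] of the Carlitz--Goss gamma function}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf R\'esum\'e}

\noindent
Nous d\'eterminons, en toute place de $\F_q(\theta)$, les relations alg\'ebriques entre les valeurs de la fonction gamma de Carlitz--Goss en des entiers $p$-adiques quelconques. Elles proviennent toutes de relations monomiales qui se lisent sur les chiffres des arguments.

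\medskip
\noindent{\bf Abstract}

\noindent
We determine, at every place of $\F_q(\theta)$, the algebraic relations among the values of the Carlitz--Goss gamma function at arbitrary $p$-adic integers. They all come from monomial relations that can be read off the digits of the arguments. This was known for rational arguments, where the values are periods of $t$-motives. An irrational argument only provides an infinite chain of Frobenius difference equations. Differentiating the chain, after Hardouin, produces iterated extensions whose unipotent Galois group is computed by linear algebra. We show that this group governs the logarithmic derivatives of the gamma values, and recover the independence of the values from that of their derivatives.

\medskip
\noindent
- Key words: Carlitz--Goss gamma function, algebraic independence, hyperderivatives, difference Galois groups, Mahler's method

\noindent
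- AMS classification: 11J93, 11J85, 12H10, 33E50

\tableofcontents

\section{Introduction}

This article concerns the algebraic relations among the values of a gamma function in positive characteristic. Let $q$ be a power of a prime $p$, $k=\F_q(\theta)$ and $k_\infty=\F_q((1/\theta))$. A number $x\in k_\infty$ is also a function of $\theta$, and its hyperderivatives are defined by $x(\theta+X)=\sum_{j\ge0}(\partial^jx)X^j$. We call $x_1,\dots,x_n$ \emph{hyperindependent} if the numbers $\partial^jx_a$ ($j\geq0$, $1\le a\le n$) are algebraically independent over $k$.

Put $[m]=\theta^{q^m}-\theta$. The product of the monic polynomials of degree $i$ is
\[
D_i=\prod_{m=1}^{i}[m]^{q^{i-m}} .
\]
For $y=\sum_{i\ge0}y_iq^i\in\Z_p$, with digits $0\le y_i<q$, Goss's interpolation of the Carlitz factorial is
\[
\Pi_\infty(y)=\prod_{i\ge0}\bigl(D_i/\theta^{iq^i}\bigr)^{y_i}\in k_\infty ,
\]
and the gamma function is $\Gamma(y)=\Pi_\infty(y-1)$ (see \cite{Go,Th2}). The best known value is $\Pi_\infty(-1)$, the one-unit part of the Carlitz period. If an integral linear combination of the digit sequences of several arguments has finite support, the corresponding monomial in the values lies in $k$. The reflection and multiplication formulas arise in this way. The analogue on $\Z_p$ of the Rohrlich--Lang conjecture asserts that these relations account for all the others.

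Using automata, Thakur \cite{Th1} and Allouche \cite{Al} proved the transcendence of values at fractions, and Mend\`es France and Yao \cite{MY} proved that $\Pi_\infty(y)$ is transcendental for every $y\in\Z_p\setminus\N$; see also \cite{WY}. These methods deal with one number at a time. For rational arguments, Chang, Papanikolas, Thakur and Yu \cite{CPTY} found all algebraic relations by means of Papanikolas's theorem on $t$-motives \cite{Pa}. The corresponding result at finite places is due to Chang, Wei and Yu \cite{CWY}; see also \cite{We}. The construction of the motives needs eventually periodic digits, and to our knowledge the question has remained open for irrational arguments. We answer it as follows.

\begin{theorem}\label{th:main}
For any elements of $\Z_p$, finite in number, the transcendence degree over $k$ of their images under $\Pi_\infty$ equals the dimension of the $\Q$-vector space spanned by their digit sequences modulo the sequences of finite support.
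\end{theorem}

\begin{theorem}\label{th:hyper}
These images are hyperindependent if and only if the digit sequences, reduced modulo $p$, are linearly independent over $\F_p$ modulo the sequences of finite support.
\end{theorem}

Similar statements hold for Goss's $v$-adic gamma function at each finite place $v$ (Theorem \ref{th:v}). They imply, for instance, that for irrational $y$ the values at $y,qy,q^2y,\dots$ are algebraically independent over the field generated by all the values at rational arguments.

The proof starts from an idea of Hardouin \cite{Ha}. Put $c_m=\sum_{l\ge0}y_{m+l}q^l\in\Z_p$ and
\[
F_m(t)=\prod_{i\ge0}\bigl(1-t/\theta^{q^{i+1}}\bigr)^{c_{m+i}},\qquad f_m(t)=(1-t/\theta^q)^{c_m}.
\]
Then $\Pi_\infty(y)=F_1(\theta)$. If $\sigma$ raises the coefficients of a series in $t$ to the $q$-th power, we have the chain of rank one equations $F_m=f_m\,\sigma(F_{m+1})$. For irrational $y$ these equations are all different, and the $f_m$ are not algebraic functions. But $\sigma$ commutes with the hyperderivatives $\partial_t^j$, so that
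\begin{equation}\label{eq:prol}
\begin{pmatrix}\partial_t^NF_m\\ \vdots\\ \partial_tF_m\\ F_m\end{pmatrix}
=
\begin{pmatrix}
f_m&\partial_tf_m&\cdots&\partial_t^Nf_m\\
 &\ddots&\ddots&\vdots\\
 & &f_m&\partial_tf_m\\
 & & &f_m
\end{pmatrix}
\,\sigma
\begin{pmatrix}\partial_t^NF_{m+1}\\ \vdots\\ \partial_tF_{m+1}\\ F_{m+1}\end{pmatrix}.
\end{equation}
This is an iterated extension of the initial equation. Divide the matrix by $f_m$. The result is unipotent and depends only on $c_m$ modulo $q^s$, as soon as $q^s>N$. So its entries are rational functions, and only finitely many matrices occur as $m$ varies.

For $n$ arguments satisfying the condition of Theorem \ref{th:hyper}, we show that the Galois group of this unipotent chain has the maximal dimension $nN$. We then show that the $nN$ numbers $\partial^j\Pi_\infty/\Pi_\infty$, $1\le j\le N$, are algebraically independent. On the other hand, a relation among the $n$ values could be differentiated, and would bound the transcendence degree by $(n-1)(N+1)$. This is absurd for $N\ge n$. The iterated extensions are thus needed for Theorem \ref{th:main}, although its statement involves no derivative.

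Section 2 computes the Galois group of a unipotent chain (Theorem \ref{th:gal}). Section 3 shows that the same group governs the values of its solution (Theorem \ref{th:spec}). Section 4 deduces Theorems \ref{th:main} and \ref{th:hyper}, and Section 5 treats the finite places.

\noindent{\bf Remark}\\
The system (\ref{eq:prol}), the removal of its rank one part and the computation of the unipotent group from the poles follow the scheme of \cite{Ha}, which deals with complex functions. Prolongations of $t$-motives were introduced by Maurischat \cite{Ma}. They are used in \cite{Na,MN} to study hyperderivatives of periods, a subject going back to Denis \cite{De}. The first logarithmic derivative is already the tool of \cite{Al,MY}. Chains of Mahler equations with varying coefficients were studied by Loxton and van der Poorten \cite{LP}. The use of a minimal relation goes back to H\"older and Ostrowski, and Lemma \ref{lem:pade} is a classical Hermite--Pad\'e argument. We do not use any of the transcendence results quoted above. The geometric gamma function and base curves of higher genus are not treated.

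\section{Computation of Galois groups}

In this section $K$ is a field of characteristic $p$, and $G$ is a commutative unipotent algebraic group over $K$, written multiplicatively.

\begin{definition}
A \emph{letter} consists of an element $\beta\in K$ which is not a $p$-th power and a $K$-morphism $g:\mathbb{A}^1\to G$ with $g(1/\beta)=1$. We denote it by the associated rational map
\[
a(w)=g\Bigl(\frac1{\beta-w}\Bigr),\qquad a(0)=1,
\]
and call the image of $g$ its \emph{curve}. A \emph{word} is an infinite sequence of letters taken from a finite set. It is \emph{reduced} if each letter that occurs in it occurs infinitely often. The \emph{Galois group} of a reduced word is the smallest closed subgroup $H$ of $G$ containing the curves of its letters.
\end{definition}

Every word becomes reduced when finitely many terms are dropped. The group $H$ is connected and defined over $K$ (\cite{Bo}, 2.2). To a word $(a_i)_{i\ge0}$ we attach
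\[
\tau_i(w)=\prod_{j\ge0}a_{i+j}(w^{q^j})\in G(K[[w]]),\qquad
\alpha_i(w)=\prod_{0\le j<i}a_j(w^{q^j})\in G(K(w)).
\]
The $\tau_i$ solve the chain $\tau_i(w)=a_i(w)\tau_{i+1}(w^q)$, and $\tau_0(w)=\alpha_i(w)\tau_i(w^{q^i})$. The name given to $H$ is justified by the main result of this section.

\begin{theorem}\label{th:gal}
Let $(a_i)_{i\ge0}$ be a reduced word with Galois group $H$. No nonzero element of $K(w)[H]$ vanishes at $\tau_0(w)$.
\end{theorem}

\subsection{Minimal relations}\label{sec:min}

The group $H$ acts on its coordinate ring $K[H]$ by $(h\cdot P)(Y)=P(Yh)$. Any finite subset of $K[H]$ lies in a stable subspace $M$ of finite dimension. As $H$ is unipotent, $M$ has a basis $b_1,b_2,\dots$ in which $H$ acts by unitriangular matrices. Let $M_{<\nu}$ be the span of $b_1,\dots,b_{\nu-1}$.

Let $K'$ be an extension of $K$, and let $\eta$ be a point of $H$, over an extension of $K'$, at which some nonzero element of $M\otimes K'$ vanishes. Take the least $\nu$ such that some $P\in b_\nu+M_{<\nu}\otimes K'$ vanishes at $\eta$. We call $P$ the \emph{minimal relation} of $\eta$ over $K'$. It has the following properties.
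\begin{enumerate}
\item[(a)] No nonzero element of $M_{<\nu}\otimes K'$ vanishes at $\eta$.
\item[(b)] For every point $h$ of $H$, $h\cdot P-P$ is a combination of $b_1,\dots,b_{\nu-1}$. If $h\in H(K')$, then $h\cdot P$ is the minimal relation of $\eta h^{-1}$.
\end{enumerate}
We say that a letter \emph{fixes} $P$ if its curve does. If all the letters of the word fixed $P$, then $H$ would fix $P$, and $P$ would be a nonzero constant. Hence:
\begin{enumerate}
\item[(c)] At least one letter of the word does not fix $P$.
\end{enumerate}

\subsection{Poles}

\begin{lemma}\label{lem:pole}
Let $(a_i)_{i\ge0}$ be a word, not necessarily reduced, whose curves lie in $H$. Let $P\in M\otimes K(w)$, and suppose that
\[
\alpha_i(w)\cdot P\in M\otimes K(w^{q^i})\quad\text{for all } i .
\]
Then $a_j$ fixes $P$ for all large $j$. If $P\in M$, then $a_j$ fixes $P$ for all $j\geq0$.
\end{lemma}

\begin{proof}
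Let $\beta_j,g_j$ be the data of $a_j$. Since $\beta_j$ is not a p-th power, $\mathfrak p_j=w^{q^j}-\beta_j$ is irreducible in $K[w]$. These primes have different degrees, so they are distinct.

Expand $g_j(z)\cdot P=\sum_{l=0}^{L}z^lP_l$ with $P_L\ne0$. Only finitely many such expansions occur. So for large $j$, all nonzero coordinates of the $P_l$ are units at $\mathfrak p_j$. If $P\in M$, this holds for all $j$. Fix such a $j$.

The vector $a_j(w^{q^j})\cdot P$ is obtained by putting $z=-1/\mathfrak p_j$, so the least valuation of its coordinates at $\mathfrak p_j$ is $-L$. For $j'\ne j$, the matrix of $a_{j'}(w^{q^{j'}})$ on $M$ is unitriangular and regular at $\mathfrak p_j$. Hence the least valuation of the coordinates of $\alpha_i\cdot P$ is also $-L$, for every $i>j$.

Now $w^{q^i}-\beta_j^{q^{i-j}}=\mathfrak p_j^{q^{i-j}}$. So the valuation at $\mathfrak p_j$ of a nonzero element of $K(w^{q^i})$ is a multiple of $q^{i-j}$. Thus $q^{i-j}$ divides $L$ for all $i>j$, and $L=0$. This gives $g_j(z)\cdot P=g_j(1/\beta_j)\cdot P=P$.
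\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gal}]
Suppose the contrary, and let $P$ be a minimal relation of $\tau_0(w)$ over $K(w)$, of index $\nu$. By (b), $\alpha_i\cdot P$ is the minimal relation of the point $\tau_i(w^{q^i})$, whose coordinates lie in $K((w^{q^i}))$. Write
\[
\alpha_i\cdot P=\sum_{0\le l<q^i}w^lP_l,\qquad P_l\in M\otimes K(w^{q^i}).
\]
These powers of $w$ are linearly independent over $K((w^{q^i}))$, so each $P_l$ vanishes at $\tau_i(w^{q^i})$. For $l\ge1$, $P_l$ is a combination of $b_1,\dots,b_{\nu-1}$, hence zero by (a). So Lemma \ref{lem:pole} applies. As the word is reduced, all its letters fix $P$, contrary to (c).
\end{proof}

\subsection{The group of an iterated extension}

Let $U$ be the group of polynomials with constant term $1$, taken modulo $X^{N+1}$. It is commutative and unipotent of dimension $N$, and it is killed by $q^s$ when $q^s>N$. It is the group of unipotent matrices of the shape (\ref{eq:prol}). For $x\in U$ and $c\in\Z^n$, write $x^c=(x^{c_1},\dots,x^{c_n})\in U^n$.

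\begin{lemma}\label{lem:lin}
Consider a reduced word in $G=U^n$ whose letters have the form
\begin{equation}\label{eq:letter}
g(z)=\Bigl(\frac{1+\ell(z)X}{1+\ell(1/\beta)X}\Bigr)^{c},
\end{equation}
with $\ell\in K[z]$ of degree one and $c\in\Z^n$. If the exponents $c$ span $\F_p^n$ modulo $p$, then $H=U^n$.
\end{lemma}

\begin{proof}
We work over an algebraic closure $\overline K$. Let $c$ be the exponent of a letter. Dividing $g(z)$ by $g(z_0)$, where $\ell(z_0)=0$, we see that $H$ contains $(1+uX)^c$ for all $u\in\overline K$. Every element of $U(\overline K)$ is a product of factors $1+uX$. So $x^c\in H$ for all $x\in U(\overline K)$. The vectors $c$ with this last property form a subgroup of $\Z^n$ that contains $q^s\Z^n$ and maps onto $\F_p^n$. This subgroup is therefore $\Z^n$.
\end{proof}

\section{Specialization}

We now take $K=\F(\varpi)$, where $\F$ is a finite field of characteristic $p$, and $\widehat K=\F((\varpi))$, with its absolute value. Put $R=\F[1/\varpi]$. A nonzero element of $R$ of degree $d$ has absolute value $|\varpi|^{-d}\ge1$. This section proves the following theorem.

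\begin{theorem}\label{th:spec}
Let $(a_i)_{i\ge i_0}$, with $i_0\ge1$, be a reduced word with Galois group $H$. No nonzero element of $K[H]$ vanishes at the point
\[
\xi=\prod_{i\ge i_0}a_i(\varpi^{q^i})\in H(\widehat K).
\]
\end{theorem}

Each factor is defined because the poles $\beta$ are not $p$-th powers. The product converges because $a_i(0)=1$.

\subsection{A lower bound for linear forms}

\begin{lemma}\label{lem:pade}
Let $f_1,\dots,f_r\in K[[w]]$ be linearly independent over $K(w)$ and convergent near $0$ in $\widehat K$. Let $c\geq1$ be an integer. There is a constant $C$ such that, for all large integers $Q$ and all nonzero $\lambda\in R^r$ with entries of degree at most $cQ$,
\[
\Bigl|\sum_j\lambda_jf_j(\varpi^Q)\Bigr|\ge|\varpi|^{CQ}.
\]
\end{lemma}

\begin{proof}
Put $e=\ord_wf_1$. For $d\ge1$ let $T=d+\lfloor d/r\rfloor$. Since $(r-1)T<r(d+1)$, there is a nonzero vector $S=S^{(d)}\in R[w]^r$, of degree at most $d$ in $w$, such that
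\[
S_jf_1-S_1f_j\equiv0\pmod{w^T}\qquad(1\le j\le r).
\]
If $\lfloor d/r\rfloor>e$, then $S_1\neq0$, since otherwise all the $S_j$ would vanish.

For any $d_0$, the vectors $S^{(d)}$ with $d\ge d_0$ span $K(w)^r$. Indeed, suppose that $\mu\in K[w]^r$ is orthogonal to all of them. Then $S_1\,(\mu\cdot f)\equiv0$ modulo $w^T$, so $\ord_w(\mu\cdot f)\ge\lfloor d/r\rfloor$ for all large $d$. Hence $\mu\cdot f=0$ and $\mu=0$.

Choose a basis of $K(w)^r$ made of vectors $S^{(d)}$ with $\lfloor d/r\rfloor\ge c+e+1$. Put $w=\varpi^Q$. For large $Q$ the determinant of this basis does not vanish at $w$. So $\lambda\cdot S(w)\ne0$ for one of its vectors $S=S^{(d)}$. As $w^{-d}\lambda\cdot S(w)\in R$, we get $|\lambda\cdot S(w)|\ge|w|^d$. Consider the identity
\[
f_1\,(\lambda\cdot S)=S_1\,(\lambda\cdot f)+\sum_j\lambda_j(S_jf_1-S_1f_j).
\]
The left side has absolute value $\gg|w|^{d+e}$. The last sum is $O(|w|^{T-c})=O(|w|^{d+e+1})$, and $S_1(w)=O(1)$. The implied constants do not depend on $Q$ or $\lambda$. Hence $|\lambda\cdot f(w)|\ge|w|^{d+e+1}$ for large $Q$.
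\end{proof}

\subsection{Proof of Theorem \ref{th:spec}}

Suppose the contrary. Let $P\in M$ be a minimal relation of $\xi$ over $K$, of index $\nu$, as in \S\ref{sec:min}. Call a letter \emph{active} if it does not fix $P$, and call an index $i$ active if $a_i$ is. By (c), there are infinitely many active indices. We use the maximum norm $\|\cdot\|$ in the basis $(b_j)$.

For $m>i_0$ put $Q=q^m$ and
\[
\xi_m=\prod_{i_0\le i<m}a_i(\varpi^{q^i})\in H(K),\qquad P_m=\xi_m\cdot P\in M .
\]
Then $\xi=\xi_m\,\tau_m(\varpi^Q)$, so that
\begin{equation}\label{eq:van}
P_m(\tau_m(\varpi^Q))=0 .
\end{equation}
Moreover $P_m$ tends to $\xi\cdot P$ in $M\otimes\widehat K$. We need two estimates.

\noindent{\it Heights.} The matrix of a letter on $M$ has entries in $K(w)$, and there are finitely many letters. So the matrix of $a_i(\varpi^{q^i})$ is a matrix over $R$ divided by an element of $R$, all degrees being $O(q^i)$. As $H$ is commutative, the inactive factors of $\xi_m$ may be omitted in computing $P_m$. Let $m'$ be the last active index below $m$. We obtain a nonzero $\rho_m\in R$ such that
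\begin{equation}\label{eq:height}
\text{the coordinates of }\rho_mP_m\text{ lie in }R\text{ and have degree }O(q^{m'}).
\end{equation}

\noindent{\it Growth.} There is $B\geq1$ such that the coefficient of $w^l$ in the matrix of any letter has norm at most $B^l$. By the ultrametric inequality the same bound holds for the matrix of the product $\tau(w)$ attached to any word in these letters. After enlarging $B$, for all such $\tau$ and all $P'\in M$,
\begin{equation}\label{eq:growth}
\text{the coefficient of }w^l\text{ in }P'(\tau(w))\text{ has absolute value}\le B^{l+1}\|P'\| .
\end{equation}
For large $m$, all these series converge at $\varpi^Q$.

Any infinite set of integers $m$ has an infinite subset along which each $a_{m+j}$, $j\ge0$, is eventually equal to a letter $a_j^*$. We let $m$ tend to infinity in such a subset, and write $\tau^*_i,\alpha_i^*$ for the products attached to the word $(a_j^*)_{j\ge0}$. For every $l_0$ and all large $m$,
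\begin{equation}\label{eq:lim}
\tau_m(w)\equiv\tau_0^*(w)\pmod{w^{l_0}} .
\end{equation}

\medskip
\noindent{\bf First case: the gaps between active indices are unbounded.}

We take the indices $m$ to be active, with $m-m'\to\infty$. Then $a_0^*$ is active, and $\|\rho_mP_m\|\le|\varpi|^{-o(Q)}$ by (\ref{eq:height}). Write
\[
\rho_mP_m(\tau_m(w))=\sum_l\mu_{m,l}w^l .
\]
Fix $l_0$. We claim that $\mu_{m,l}=0$ for all $l<l_0$ when $m$ is large. By (\ref{eq:lim}), these coefficients are then given by fixed $K$-linear forms in the coordinates of $\rho_mP_m$, which lie in $R$. So those which are nonzero are bounded below in absolute value, independently of $m$. If $l<l_0$ were the first index with $\mu_{m,l}\ne0$, then (\ref{eq:van}) and (\ref{eq:growth}) would give
\[
|\mu_{m,l}|\le B^{l+2}\,|\varpi|^{Q}\,\|\rho_mP_m\|,
\]
which tends to $0$. The claim follows.

Thus $P_m(\tau_0^*(w))\equiv0$ modulo $w^{l_0}$ for large $m$. Letting $m$ and then $l_0$ tend to infinity, we get $P(\xi\,\tau_0^*(w))=0$ in $\widehat K[[w]]$. By (b), $\tau_0^*(w)\cdot P-P$ is a power series with coefficients in $M_{<\nu}$. We have just seen that these coefficients vanish at $\xi$, so they are zero by (a). Hence $\tau_0^*(w)$ fixes $P$, and
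\[
\alpha_i^*(w)\cdot P=\tau_i^*(w^{q^i})^{-1}\cdot P .
\]
The coordinates of this vector lie in $K(w)\cap K((w^{q^i}))=K(w^{q^i})$. By Lemma \ref{lem:pole}, $a_0^*$ fixes $P$. This is a contradiction.

\medskip
\noindent{\bf Second case: the gaps between active indices are bounded.}

The limit word then has infinitely many active terms. After adding a constant to all our indices $m$, we may assume that it is reduced. Its Galois group $H^*\subset H$ does not fix $P$.

Let $M_0\subset M$ be the subspace of functions vanishing on $H^*$, and let $b'_1,\dots,b'_r$ be a basis of a complement. By Theorem \ref{th:gal}, the series $f_j(w)=b'_j(\tau_0^*(w))$ are linearly independent over $K(w)$. After multiplying $\rho_m$ by a fixed element of $R$, (\ref{eq:height}) gives
\[
\rho_mP_m\equiv\sum_j\lambda_{m,j}b'_j\pmod{M_0},\qquad\lambda_{m,j}\in R,\quad\deg\lambda_{m,j}\le cQ,
\]
and $\|\rho_mP_m\|\le|\varpi|^{-cQ}$, with $c$ independent of $m$. By (\ref{eq:van}), (\ref{eq:growth}) and (\ref{eq:lim}), for any $l_0$ and all large $m$,
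\begin{align*}
\Bigl|\sum_j\lambda_{m,j}f_j(\varpi^Q)\Bigr|
&=\bigl|\rho_mP_m(\tau_0^*(\varpi^Q))-\rho_mP_m(\tau_m(\varpi^Q))\bigr|\\
&\le B^{l_0+1}|\varpi|^{(l_0-c)Q}.
\end{align*}
Take $l_0>C+c$, with $C$ given by Lemma \ref{lem:pade}. That lemma forces all the $\lambda_{m,j}$ to vanish for large $m$. So $P_m\in M_0$, and in the limit the function $h\mapsto P(\xi h)$ vanishes on $H^*$.

By (b) we can write, for $h$ in $H^*$,
\[
h\cdot P-P=\sum_i\varphi_i(h)P'_i,
\]
with $P'_i\in M_{<\nu}$ and with $\varphi_i\in K[H^*]$ linearly independent over $K$, hence over $\widehat K$. Evaluation at $\xi$ shows that $P_i'(\xi)=0$ for all $i$. By (a) the $P'_i$ are zero. So $H^*$ fixes $P$, a contradiction. This completes the proof of Theorem \ref{th:spec}.\qed

\section{Hypertranscendence of gamma values at the infinite place}

For a bounded sequence of integers $e=(e_i)_{i\ge0}$, put
\[
\Pi_\infty[e]=\prod_{i\ge0}(D_i/\theta^{iq^i})^{e_i}.
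\]
The map $e\mapsto\Pi_\infty[e]$ is a group homomorphism, which sends sequences of finite support into $k^*$. From now on, linear independence and dimension for sequences are understood \emph{modulo the sequences of finite support}. Theorems \ref{th:main} and \ref{th:hyper} are special cases of the following statement.

\begin{theorem}\label{th:inf}
Let $e^1,\dots,e^n$ be bounded sequences of integers, and put $x_a=\Pi_\infty[e^a]$.
\begin{enumerate}
\item[i)] The numbers $x_1,\dots,x_n$ are hyperindependent if and only if the reductions of $e^1,\dots,e^n$ modulo $p$ are linearly independent over $\F_p$.
\item[ii)] The transcendence degree of $k(x_1,\dots,x_n)$ over $k$ is the dimension of the $\Q$-span of $e^1,\dots,e^n$. The Zariski closure of $(x_1,\dots,x_n)$ over $\overline k$ is a translate of a subtorus of $\mathbb{G}_m^n$.
\end{enumerate}
\end{theorem}

\subsection{From the derivatives to the values}

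In this paragraph $v$ is any place of $k$. The operators $\partial^j$ extend continuously to the completion $k_v$, and $x\mapsto x(\theta+X)=\sum_j(\partial^jx)X^j$ is a ring homomorphism. We have $[k_v:k_v^p]=p$ and $\theta\notin k_v^p$. In particular, $k_v$ is separable over $k$.

\begin{lemma}\label{lem:amp}
Let $x_1,\dots,x_n\in k_v$, and let $t_s$ be the transcendence degree over $k$ of the $\partial^jx_a$ with $0\le j<q^s$. Then $t_{s+1}\le q\,t_s$ for all $s\ge0$. Consequently, if $t_s\ge n(q^s-1)$ for all $s$, then $x_1,\dots,x_n$ are hyperindependent.
\end{lemma}

\begin{proof}
We first prove $t_1\le q\,t_0$. The extension $k(x_1,\dots,x_n)/k$ is separable. Let $z_1,\dots,z_{t_0}$ be a separating transcendence basis, and let $\Phi$ be the minimal polynomial of $x_a$ over $k(z_1,\dots,z_{t_0})$. Replace $\theta$ by $\theta+X$ in the equation $\Phi(x_a)=0$, and take the coefficient of $X^j$. Since $\Phi'(x_a)\ne0$, induction on $j$ shows that $\partial^jx_a$ lies in the field generated over $k$ by $x_a$ and the $\partial^iz_b$ with $i\le j$. Hence $t_1\le q\,t_0$.

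For $Q=q^s$, each $x\in k_v$ can be written uniquely as $x=\sum_{i<Q}\theta^ix_{(i)}^Q$. We call the $x_{(i)}\in k_v$ its components of level $s$. For $j<Q$,
\[
\partial^jx=\sum_{j\le i<Q}\binom ij\theta^{i-j}x_{(i)}^Q ,
\]
which is a unitriangular system over $k$. So $t_s$ is the transcendence degree of the components of level $s$ of the $x_a$. The components of level $s+1$ are the components of level $1$ of these. The first step, applied to the family of components of level $s$, therefore gives $t_{s+1}\le q\,t_s$.

The sequence $t_s/q^s$ is thus non-increasing. Under the last hypothesis its limit is at least $n$. Hence $t_s=nq^s$ for every $s$.
\end{proof}

\subsection{The iterated extension}\label{sec:iter}

Fix $s\ge1$ and $N=q^s-1$. For $x\in k_v^*$ put
\[
J(x)=\frac{x(\theta+X)}{x}=1+\sum_{j=1}^N\frac{\partial^jx}{x}X^j\in U(k_v).
\]
The map $J$ is a continuous homomorphism which kills the $q^s$-th powers. For $m\ge s$ we have $J([m])=u_m$, where $u_m=1-X/[m]$. So the formula for $D_i$ gives
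\begin{equation}\label{eq:JD}
J(D_i)=\prod_{0\le l<s}u_{i-l}^{\,q^l}\qquad(i\ge2s).
\end{equation}

Return to $v=\infty$, and write $e_i=(e^1_i,\dots,e^n_i)\in\Z^n$. For $i\ge s$, $J$ kills $\theta^{iq^i}$. Since $u_m\to1$ and the exponents are bounded, we may rearrange the product of the $J(D_i)^{e_i}$. For every large $m_0$ we obtain
\begin{equation}\label{eq:Jx}
(J(x_1),\dots,J(x_n))=\kappa\prod_{m\ge m_0}u_m^{c_m},\qquad c_m=\sum_{0\le l<s}q^le_{m+l},
\end{equation}
with $\kappa\in U^n(k)$.

Take $K=k$, $\varpi=\beta=1/\theta$ and $\ell(z)=\beta-\beta^2z$. Then $\ell(1/\beta)=0$, and
\[
\ell\Bigl(\frac1{\beta-w}\Bigr)=-\frac{w}{1-\theta w}=-\frac1{[m]}\qquad\text{for }w=\varpi^{q^m}.
\]
So $u_m^{c_m}=a_m(\varpi^{q^m})$, where $a_m$ is the letter (\ref{eq:letter}) with exponent $c_m$. The $c_m$ take finitely many values. Hence $(a_m)_{m\ge m_0}$ is a word, and it is reduced if $m_0$ is large enough.

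\subsection{Proof of Theorem \ref{th:inf}}\label{sec:proof}

\noindent i) Suppose that the $e^a$ are linearly independent modulo $p$. This means that the vectors $e_m$, $m\ge m_0$, span $\F_p^n$ for every $m_0$. As $c_m\equiv e_m$ modulo $p$, Lemma \ref{lem:lin} shows that the Galois group of our word is $U^n$. By Theorem \ref{th:spec} and (\ref{eq:Jx}), the $nN$ numbers $\partial^jx_a/x_a$, $1\le j\le N$, are algebraically independent over $k$. So $t_s\ge n(q^s-1)$ for all $s$, and Lemma \ref{lem:amp} shows that the $x_a$ are hyperindependent.

Conversely, suppose that the terms of $\sum_ar_ae^a$ are eventually divisible by $p$, where the integers $r_a$ are not all divisible by $p$. Then $\prod_ax_a^{r_a}$ is an element of $k^*$ times a $p$-th power. So $\sum_ar_a\,\partial^1x_a/x_a\in k$, which is a nontrivial relation.

\noindent ii) Let $\Lambda\subset\Z^n$ be the subgroup generated by the vectors that occur infinitely often in $(e_i)$. A combination $\sum_ar_ae^a$ has finite support exactly when $r$ is orthogonal to $\Lambda$. So the rank $d$ of $\Lambda$ is the dimension in the statement.

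Let $\gamma_1,\dots,\gamma_d$ be a basis of $\Lambda$. There are bounded sequences of integers $\varepsilon^1,\dots,\varepsilon^d$ such that $e_i=\sum_l\varepsilon^l_i\gamma_l$ for large $i$. The vectors that occur infinitely often in $(\varepsilon_i^1,\dots,\varepsilon^d_i)$ generate $\Z^d$, so the $\varepsilon^l$ are linearly independent modulo $p$. By i), the numbers $z_l=\Pi_\infty[\varepsilon^l]$ are algebraically independent. Finally,
\[
x_a\in k^*\prod_{l=1}^dz_l^{\gamma_{l,a}},
\]
and the matrix $(\gamma_{l,a})$ has rank $d$. Both assertions follow.\qed

\paragraph{Examples}
\begin{enumerate}
\item The number $\Pi_\infty(y)$ and all its hyperderivatives are algebraically independent if and only if infinitely many digits of $y$ are prime to $p$.
\item Let $y=\sum_{i\ge0}q^{i^2}$ and $y'=\sum_{l\text{ prime}}q^l$. Then $\Pi_\infty(y)$, $\Pi_\infty(y')$ and $\Pi_\infty(-1)$ are hyperindependent. Indeed the digit vectors $(1,0,q-1)$, $(0,1,q-1)$ and $(0,0,q-1)$ all occur infinitely often.
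\item The arguments with digits of period $h$ give a field of transcendence degree $h$, as in \cite{CPTY}.
\end{enumerate}

\section{Hypertranscendence of gamma values at the finite places}

\subsection{Statement of the results}

Let $v\in\F_q[\theta]$ be monic and irreducible of degree $\delta$. Let $D_{i,v}$ be $-1$ times the product of the monic polynomials of degree $i$ that are prime to $v$. Thus
\begin{equation}\label{eq:Dv}
D_{i,v}=-\frac{D_i}{v^{q^{i-\delta}}D_{i-\delta}}\qquad(i\ge\delta).
\end{equation}
Goss showed that $D_{i,v}\to1$ in $k_v$, and defined $\Pi_v(y)=\prod_iD_{i,v}^{y_i}$ for $y\in\Z_p$ (\cite{Go}, Chapter 9; \cite{Th2}, Chapter 4). For a bounded sequence of integers $e$, put
\[
\Pi_v[e]=\prod_{i\ge0}D_{i,v}^{e_i},\qquad(\Delta e)_i=e_i-e_{i+\delta}.
\]

\begin{theorem}\label{th:v}
Let $e^1,\dots,e^n$ be bounded sequences of integers, for instance the digit sequences of $n$ elements of $\Z_p$. Put $x_a=\Pi_v[e^a]$.
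\begin{enumerate}
\item[i)] The numbers $x_1,\dots,x_n$ are hyperindependent if and only if the reductions of $\Delta e^1,\dots,\Delta e^n$ modulo $p$ are linearly independent over $\F_p$.
\item[ii)] The transcendence degree of $k(x_1,\dots,x_n)$ over $k$ is the dimension of the $\Q$-span of $\Delta e^1,\dots,\Delta e^n$. The Zariski closure of $(x_1,\dots,x_n)$ over $\overline k$ is a translate of a subtorus of $\mathbb{G}_m^n$.
\end{enumerate}
\end{theorem}

For the arguments with digits of period $h$, the transcendence degree is $h-\gcd(h,\delta)$, which is the value found in \cite{CWY}.

\subsection{Proofs}

Let $\zeta\in k_v$ be the root of $v$ that is congruent to $\theta$. Put $\varpi=\theta-\zeta$ and $K=\F_{q^\delta}(\varpi)$, so that $k_v=\F_{q^\delta}((\varpi))$ and $K$ is finite over $k$.

\medskip
\noindent A) \emph{Algebraic values.} The next lemma is known: it reflects Thakur's analogue of the Gross--Koblitz formula (\cite{Th2}, Chapter 4). We include a proof.

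\begin{lemma}\label{lem:alg}
If $\Delta e$ has finite support, then $\Pi_v[e]$ is algebraic over $k$.
\end{lemma}

\begin{proof}
For $x\in k_v^*$ put $x^\flat=x\,v^{-\ord_vx}$. As $D_{i,v}$ is a unit, (\ref{eq:Dv}) reads $D_{i,v}=-D_i^\flat/D_{i-\delta}^\flat$. So for $r\ge0$,
\[
\omega_r:=D_r^\flat\prod_{j\ge1}D_{r+j\delta,v}=\lim_{j\to\infty}(-1)^jD^\flat_{r+j\delta},
\]
and $\omega_{r+\delta}=-\omega_r\neq0$. The relation $D_{i+1}=[i+1]D_i^q$ gives in the limit
\[
\omega_{r+1}=(\zeta^{q^{r+1}}-\theta)^\flat\,\omega_r^q .
\]
Hence $\omega_r^{q^\delta-1}\in K$. If $\Delta e$ has finite support, $\Pi_v[e]$ is an element of $k^*$ times a monomial in $\omega_0,\dots,\omega_{\delta-1}$.
\end{proof}

\noindent B) \emph{The iterated extension.} Keep $s$, $N$, $J$ and $u_m$ as in \S\ref{sec:iter}. By (\ref{eq:JD}) and (\ref{eq:Dv}),
\[
J(D_{i,v})=\prod_{0\le l<s}(u_{i-l}/u_{i-l-\delta})^{q^l}\qquad(i\ge2s+\delta).
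\]
Put $\beta_m=\theta-\zeta^{q^m}$. This sequence has period $\delta$, and $\beta_m$ is not a $p$-th power in $K$. Since $[m]=\varpi^{q^m}-\beta_m$, the element
\[
\tilde u_m=\frac{u_m}{1+X/\beta_m}=\frac{1+X/(\beta_m-\varpi^{q^m})}{1+X/\beta_m}
\]
tends to $1$, and $u_m/u_{m-\delta}=\tilde u_m/\tilde u_{m-\delta}$. Rearranging as before, we get for every large $m_0$
\[
(J(x_1),\dots,J(x_n))=\kappa\prod_{m\ge m_0}\tilde u_m^{c_m},\qquad c_m=\sum_{0\le l<s}q^l(\Delta e)_{m+l},
\]
with $\kappa\in U^n(K)$. Here $\tilde u_m^{c_m}=a_m(\varpi^{q^m})$, where $a_m$ is the letter (\ref{eq:letter}) with $\beta=\beta_m$, $\ell(z)=z$ and $c=c_m$. These letters are finite in number, and $c_m\equiv(\Delta e)_m$ modulo $p$.

\medskip
\noindent C) \emph{Proof of Theorem \ref{th:v}.} If the $\Delta e^a$ are linearly independent modulo $p$, then B), Lemma \ref{lem:lin} and Theorem \ref{th:spec} give $t_s\ge n(q^s-1)$ for all $s$. By Lemma \ref{lem:amp}, the $x_a$ are hyperindependent.

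Otherwise there is $r\in\Z^n$, nonzero modulo $p$, such that $\sum_ar_ae^a$ is the sum of an eventually $\delta$-periodic sequence and of $p$ times a bounded sequence of integers. By Lemma \ref{lem:alg}, $\prod_ax_a^{r_a}$ is a $p$-th power times an algebraic element of $k_v$. This element is separable over $k$, so its derivative is algebraic. Hence $\sum_ar_a\,\partial^1x_a/x_a$ is algebraic. This proves i).

For ii), let $\gamma_1,\dots,\gamma_d$ be a basis of the group $\Lambda$ generated by the vectors that occur infinitely often in $((\Delta e)_i)$. As in \S\ref{sec:proof}, $d$ is the dimension in the statement. For large $i$, the class of $e_i$ modulo $\Lambda$ depends only on $i$ modulo $\delta$. So, for large $i$,
\[
e_i=e'_i+\sum_{l=1}^d\varepsilon_i^l\gamma_l ,
\]
where $(e_i')$ is a $\delta$-periodic sequence in $\Z^n$ and the $\varepsilon^l$ are bounded sequences of integers. The vectors that occur infinitely often in $((\Delta\varepsilon^1)_i,\dots,(\Delta\varepsilon^d)_i)$ generate $\Z^d$. By i), the numbers $z_l=\Pi_v[\varepsilon^l]$ are algebraically independent. By Lemma \ref{lem:alg}, $x_a$ is a nonzero algebraic number times $\prod_lz_l^{\gamma_{l,a}}$, and ii) follows.\qed

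\paragraph{Application}

\begin{coro}
Let $v$ be any place of $k$, finite or infinite, and let $y\in\Z_p\setminus\Q$. The numbers $\Pi_v(q^jy)$, $j\ge0$, are algebraically independent over the field generated over $k$ by the values $\Pi_v(r)$, $r\in\Q\cap\Z_p$.
\end{coro}

\begin{proof}
For $v=\infty$, let $\Delta$ be the identity. Rational arguments have eventually periodic digits, and the digit sequence of $q^jy$ is a shift of that of $y$. By Theorems \ref{th:inf} and \ref{th:v}, it suffices to show that no nontrivial linear combination of shifts of $\Delta(y_i)_{i\ge0}$ is eventually periodic. If one were, the digits of $y$ would eventually satisfy a nontrivial linear recurrence with constant coefficients. Since they take finitely many values, they would be eventually periodic, and $y$ would be rational.
\end{proof}

\end{document}
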